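\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bg}{\bar g}
\newcommand{\ep}{\varepsilon}

\title[Local rigidity for the hemisphere]{Local scalar curvature rigidity\\ for the hemisphere and its subdomains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study metrics on the hemisphere $\mathbb S^n_+$ with scalar curvature at least $n(n-1)$. We prove that if such a metric has minimal boundary and is $C^2$-close to the round one, then its boundary area is at most that of the equator, with equality only in the round case. In particular, Min-Oo's conjecture, which is false in general, holds near the round metric. The area bound fails in every weaker topology $W^{2,p}$, $p<\infty$. We also show that the rigidity theorem of Brendle and Marques holds for every geodesic ball of radius less than $\pi/2$, which is the optimal range. The proofs rest on a Reilly-type formula weighted by the static potential.
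\end{abstract}

\maketitle

\section{Introduction}

A compact Riemannian manifold $(M^n,g)$ with boundary is called \emph{static} if it carries a smooth function $f$, positive in the interior and zero on $\partial M$, such that
\begin{equation}\label{static}
-(\Delta f)g+\nabla^2f-fRic=0.
\end{equation}
The basic example is the hemisphere $\mathbb S^n_+=\{x\in\mathbb S^n: x_{n+1}\ge0\}$, with the round metric $\bg$ and the potential $f=x_{n+1}$. It is a time-symmetric slice of the static region of de Sitter space, and its equator $\Sigma$ is the cosmological horizon. We assume throughout that $n\ge3$.

Equation \eqref{static} prevents the scalar curvature from being increased to first order by a compactly supported deformation \cite{FM}. In analogy with the positive mass theorem, Min-Oo \cite{MO} conjectured that a compact manifold with $R\ge n(n-1)$, whose boundary is totally geodesic and isometric to $\mathbb S^{n-1}$, must be the hemisphere. Hang and Wang confirmed this for metrics conformal to $\bg$ \cite{HW1} and for $Ric\ge(n-1)g$ \cite{HW2}. In dimension three, related rigidity statements and area bounds were obtained by Boucher, Gibbons and Horowitz \cite{BGH} for static metrics, by Eichmair \cite{E} under Ricci curvature and isoperimetric assumptions, and by Marques and Neves \cite{MN} for min-max spheres.

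Brendle, Marques and Neves \cite{BMN} disproved the conjecture in all dimensions $n\ge 3$. They first construct arbitrarily small smooth deformations of $\bg$ with $R>n(n-1)$, the same boundary metric, and \emph{positive} mean curvature. A gluing in a thin collar then makes the boundary totally geodesic, but does not preserve smallness in $C^2$. This leaves open whether the conjecture holds near $\bg$. Miao and Tam \cite{MT} obtained local rigidity after adding the hypothesis that the volume is at least that of the hemisphere.

A second question concerns smaller domains. Brendle and Marques \cite{BM} proved that the geodesic ball $\{f\ge c\}$ is locally rigid if $c\ge 2/\sqrt{n+3}$: a $C^2$-small deformation that fixes the boundary metric, and decreases neither the scalar curvature nor the boundary mean curvature, is trivial. Cox, Miao and Tam \cite{CMT} lowered this to smaller positive thresholds and treated certain convex domains; see also \cite{QY} for small balls in static spaces. The statement is false for $c=0$ by \cite{BMN}. As far as we know, the optimal range of $c$ has not been determined.

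We answer both questions. Our starting point is the work of Di\'ogenes, Gon\c calves and Ribeiro \cite{DGR}. They use the potential of a $V$-static manifold as the weight in the Reilly formula of Qiu and Xia \cite{QX}. The static equation removes the curvature terms, and the vanishing of the weight leaves only the square of the normal derivative on the boundary. This yields sharp Steklov estimates; see also \cite{XX}, where the weight is built from the distance to the boundary. We apply this identity to the divergence-free vector fields obtained by contracting a transverse traceless tensor with the gradients of the coordinate functions. It gives a Steklov-type inequality for such tensors (Proposition~\ref{trace}), which controls the boundary term in the second variation of the scalar curvature. Our first result is the following.

\begin{theorem}\label{thmA}
There is $\ep=\ep(n)>0$ with the following property. Let $g$ be a smooth metric on $\mathbb S^n_+$ such that $\|g-\bg\|_{C^2}\le\ep$, $R_g\ge n(n-1)$, and $\Sigma$ is minimal for $g$. Then
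\begin{equation}\label{area}
|\Sigma|_g\le|\mathbb S^{n-1}|.
\end{equation}
Equality holds if and only if $g=\psi^*\bg$ for a diffeomorphism $\psi$ of $\mathbb S^n_+$.
\end{theorem}

Thus de Sitter space has the largest horizon area among nearby time-symmetric initial data satisfying the energy condition. The equality case gives the local form of Min-Oo's conjecture.

\begin{corollary}
Let $g$ be a smooth metric on $\mathbb S^n_+$ with $\|g-\bg\|_{C^2}\le\ep(n)$ and $R_g\ge n(n-1)$. If $\Sigma$ is totally geodesic and isometric to $\mathbb S^{n-1}$, then $g$ is isometric to $\bg$.
\end{corollary}

By \cite{BMN}, minimality cannot be relaxed to $H_g\ge0$ in Theorem~\ref{thmA}. A variant of their construction shows that the topology cannot be relaxed either.

\begin{theorem}\label{thmB}
There are smooth metrics $g_t$ on $\mathbb S^n_+$, bounded in $C^2$ and converging to $\bg$ in $W^{2,p}$ for every $p<\infty$ as $t\to0$, such that $R_{g_t}\ge n(n-1)$, $\Sigma$ is minimal for $g_t$, and $|\Sigma|_{g_t}>|\mathbb S^{n-1}|$.
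\end{theorem}

We next consider subdomains. Here no condition on size or convexity is needed.

\begin{theorem}\label{thmC}
Let $\Omega$ be a compact smooth domain in the open hemisphere such that $\mathbb S^n_+\setminus\Omega$ is connected. There is $\ep=\ep(\Omega)>0$ with the following property. Let $g$ be a smooth metric on $\Omega$ such that $\|g-\bg\|_{C^2(\Omega)}\le\ep$, the metrics $g$ and $\bg$ induce the same metric on $\partial\Omega$, and
\[
R_g\ge n(n-1)\ \text{ in }\Omega,\qquad H_g\ge H_{\bg}\ \text{ on }\partial\Omega.
\]
Then $g=\psi^*\bg$ for a diffeomorphism $\psi$ of $\Omega$ that fixes $\partial\Omega$ pointwise.
\end{theorem}

In particular, we obtain the optimal form of the Brendle--Marques theorem.

\begin{corollary}
The conclusion of Theorem~\ref{thmC} holds for every geodesic ball in $\mathbb S^n$ of radius less than $\pi/2$.
\end{corollary}

Our results are local in the space of metrics, and the overall scheme (gauge fixing followed by a weighted second variation) is that of \cite{FM,BM}. A related positivity of the linearized energy of de Sitter space can be seen mode by mode from the master equations of Kodama and Ishibashi \cite{KI}, which we do not use.

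Section~\ref{back} contains the weighted Reilly formula, the inequality for transverse traceless tensors, and the nonlinear estimate derived from it. The theorems are proved in Section~\ref{proofs}.

\section{Background}\label{back}

We write $M=\mathbb S^n_+$ and denote by $\nu$ the outward unit normal. Derivatives, norms, traces and measures refer to $\bg$ unless otherwise indicated. The coordinate functions and $f=x_{n+1}$ satisfy
\begin{equation}\label{coord}
\nabla^2x_\alpha=-x_\alpha\bg,\qquad |\nabla f|^2=1-f^2,\qquad \nabla f=-\nu\ \text{ on }\Sigma.
\end{equation}
For a symmetric $2$-tensor $h$, let $hZ$ be the vector field dual to $h(Z,\cdot)$. We call a smooth tensor $h$ \emph{admissible} if
\[
\dv h=0\ \text{ in }M,\qquad h(\nu,T)=0\ \text{ for all }T\in T\Sigma.
\]
We use the norms
\[
\|h\|_f^2=\int_Mf\big(|\nabla h|^2+|h|^2\big),\qquad
\|w\|_*=\sup\Big\{\int_Mw\phi:\ \|\phi\|_{H^1(M)}\le1\Big\}.
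\]
The following lemma deals with the degeneracy of the weight along $\Sigma$.

\begin{lemma}\label{hardy}
There is $C=C(n)$ such that
\begin{enumerate}
\item[(i)] $\|h\|_{L^2(M)}\le C\|h\|_f$ for every smooth tensor $h$;
\item[(ii)] $\|w\|_*^2\le C\eta\int_Mfw$ for every measurable function with $0\le w\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating $\dv(f|h|^2\nabla f)$ gives
\[
\int_M|h|^2=(n+1)\int_Mf^2|h|^2-\int_Mf\langle\nabla f,\nabla|h|^2\rangle,
\]
and (i) follows from Young's inequality.

For (ii), note that $w^2\le2\eta fw$ on $\{f\ge\frac12\}$. On $\{f\le\frac12\}$ use coordinates $(t,\omega)\in[0,\frac12]\times\Sigma$ with $t=f$. Since $\int_0^tw\le\eta t$, we have
\[
\Big(\int_0^{1/2}w\,dt\Big)^2\le2\eta\int_0^{1/2}tw\,dt .
\]
Moreover $\int_\Sigma\sup_t\phi^2\le C\|\phi\|_{H^1}^2$. The Cauchy--Schwarz inequality on $\Sigma$ finishes the proof.
\end{proof}

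\subsection{Weighted Reilly formula}

Let $\nabla^+Z$ and $\nabla^-Z$ be the symmetric and skew-symmetric parts of $\nabla Z$. When $Z$ is the gradient of a harmonic function, the next identity is the case of the hemisphere in \cite[Proposition~3]{DGR}.

\begin{proposition}\label{reilly}
Every smooth divergence-free vector field $Z$ on $M$ satisfies
\begin{equation}\label{reillyeq}
\int_Mf\big(|\nabla^+Z|^2-|\nabla^-Z|^2+n|Z|^2\big)=\int_\Sigma\langle Z,\nu\rangle^2.
\end{equation}
\end{proposition}

\begin{proof}
Since $\dv Z=0$,
\[
\dv\big(f\nabla_ZZ-\langle\nabla f,Z\rangle Z\big)=f\,\nabla_iZ_j\nabla_jZ_i+(fRic-\nabla^2f)(Z,Z).
\]
Here $fRic-\nabla^2f=nf\bg$. Integrate and use \eqref{coord}.
\end{proof}

We now derive the key inequality of the paper.

\begin{proposition}\label{trace}
Let $k$ be admissible and traceless. Then
\begin{equation}\label{trace1}
\int_\Sigma k(\nu,\nu)^2\le\int_Mf\big(|\nabla k|^2+|k|^2\big).
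\end{equation}
Moreover, there is $\theta=\theta(n)<1$ such that
\begin{equation}\label{trace2}
\int_\Sigma k(\nu,\nu)^2\le\theta\int_Mf\big(|\nabla k|^2+2|k|^2\big).
\end{equation}
\end{proposition}

\begin{proof}
For $1\le\alpha\le n+1$ put $Y^\alpha=k\nabla x_\alpha$, and write $Y=Y^{n+1}=k\nabla f$. By \eqref{coord},
\begin{equation}\label{DY}
\nabla_iY^\alpha_j=(\nabla_ik)(e_j,\nabla x_\alpha)-x_\alpha k_{ij}
\end{equation}
in an orthonormal frame. Hence each $Y^\alpha$ is divergence-free, and
\[
\sum_\alpha|Y^\alpha|^2=|k|^2,\qquad \sum_\alpha|\nabla Y^\alpha|^2=|\nabla k|^2+|k|^2.
\]
On $\Sigma$ we have $\langle Y,\nu\rangle=-k(\nu,\nu)$, and $\langle Y^\alpha,\nu\rangle=0$ for $\alpha\le n$. Set $B=\int_\Sigma k(\nu,\nu)^2$. Proposition~\ref{reilly} gives
\begin{align*}
\int_Mf|\nabla Y|^2&=B+\int_Mf\big(2|\nabla^-Y|^2-n|Y|^2\big),\\
\int_Mf|\nabla Y^\alpha|^2&=\int_Mf\big(2|\nabla^+Y^\alpha|^2+n|Y^\alpha|^2\big),\qquad\alpha\le n.
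\end{align*}
Adding these identities, we obtain
\begin{equation}\label{sum}
\int_Mf\big(|\nabla k|^2+|k|^2\big)-B=\int_MfP,
\end{equation}
where
\[
P=2|\nabla^-Y|^2+2\sum_{\alpha\le n}|\nabla^+Y^\alpha|^2+n|k|^2-2n|Y|^2.
\]
We show that $P$ has nonnegative integral on each level set $\Sigma_t=\{f=t\}$, $0<t<1$.

The set $\Sigma_t$ is a round sphere of radius $s=\sqrt{1-t^2}$, with unit normal $e=\nabla f/s$. Let $D$ be its gradient and let $a=k(e,e)$. For $T\in T\Sigma_t$ define
\[
b(T)=k(e,T),\qquad U(T)=(\nabla_ek)(e,T),\qquad W(T)=(\nabla_Tk)(e,e).
\]
Since $\nabla_Te=-(t/s)T$, we have $sW=s\,Da+2tb$.

By \eqref{DY}, $\langle\nabla_eY,T\rangle-\langle\nabla_TY,e\rangle=s(U-W)(T)$. Therefore $2|\nabla^-Y|^2\ge s^2|U-W|^2$. Next, $\langle\nabla_eY^\alpha,e\rangle$ is the $\alpha$-th component of the vector $(\nabla_ek)e-ax\in\mathbb R^{n+1}$. The projection of this vector to $T\Sigma_t\subset\mathbb R^n\times\{0\}$ is $U$, so $\sum_{\alpha\le n}|\nabla^+Y^\alpha|^2\ge|U|^2$. As $s\le 1$ and $|U-W|^2+2|U|^2\ge\frac23|W|^2$, it follows that
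\[
2|\nabla^-Y|^2+2\sum_{\alpha\le n}|\nabla^+Y^\alpha|^2\ge\tfrac23|s\,Da+2tb|^2.
\]
Since $k$ is traceless, $|k|^2\ge\frac n{n-1}a^2+2|b|^2$, while $|Y|^2=s^2(a^2+|b|^2)$. Thus
\[
n|k|^2-2n|Y|^2\ge2nt^2|b|^2-\frac{n(n-2)}{n-1}a^2.
\]
We add the last two inequalities and minimize over $b$ to get
\begin{equation}\label{Pbound}
P\ge\frac{2n}{3n+4}\,s^2|Da|^2-\frac{n(n-2)}{n-1}\,a^2.
\end{equation}

We claim that $a$ is orthogonal on $\Sigma_t$ to $1,x_1,\dots,x_n$. Indeed, the flux of $Y$ through $\Sigma_t$ vanishes, so $\int_{\Sigma_t}a=0$. For $\alpha\le n$, the field $\xi=f\nabla x_\alpha-x_\alpha\nabla f$ is Killing, so $k\xi$ is divergence-free. Its restriction to $\Sigma_t$ is $tY^\alpha-x_\alpha Y$. Both $k\xi$ and $Y^\alpha$ have zero flux, whence $\int_{\Sigma_t}x_\alpha a=0$.

The next eigenvalue of $\Sigma_t$ is $2n/s^2$, so $\int_{\Sigma_t}s^2|Da|^2\ge2n\int_{\Sigma_t}a^2$. Finally,
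\[
\frac{4n^2}{3n+4}\ge\frac{n(n-2)}{n-1},
\]
because this is equivalent to $n^2-2n+8\ge0$. Hence $\int_{\Sigma_t}P\ge0$ by \eqref{Pbound}, and \eqref{sum} proves \eqref{trace1}.

For \eqref{trace2}, note that each $\nabla_ik$ is traceless and symmetric, so its operator norm is at most $\sqrt{(n-1)/n}\,|\nabla_ik|$. By \eqref{DY}, $|\nabla Y|\le\sqrt{(n-1)/n}\,|\nabla k|+|k|$. Then \eqref{reillyeq} yields
\[
B\le\int_Mf\big(|\nabla Y|^2+n|Y|^2\big)\le\Big(1-\frac1{2n}\Big)\int_Mf|\nabla k|^2+C\int_Mf|k|^2.
\]
A convex combination of this inequality, taken with a small weight, and \eqref{trace1} gives \eqref{trace2}.
\end{proof}

\subsection{Expansion of the scalar curvature}

Let $g=\bg+h$ with $|h|\le\frac12$, and put $u=\tr h$ and $S=R_g-n(n-1)$. The difference of the two connections is $\Gamma^k_{ij}=\frac12g^{kl}(\nabla_ih_{jl}+\nabla_jh_{il}-\nabla_lh_{ij})$. Tracing the formula for the Ricci tensor in terms of $\Gamma$, we get (cf.\ \cite{BM,LL})
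\begin{equation}\label{divform}
S=\dv\mathcal X+\mathcal P+(n-1)\big(g^{ij}\bg_{ij}-n\big),
\end{equation}
where
\begin{align*}
\mathcal X^k&=g^{kl}g^{ij}(\nabla_ih_{jl}-\nabla_lh_{ij}),\\
\mathcal P&=-\Gamma^k_{ij}\nabla_kg^{ij}+\Gamma^i_{ij}\nabla_kg^{jk}+g^{ij}\big(\Gamma^k_{kl}\Gamma^l_{ij}-\Gamma^k_{il}\Gamma^l_{kj}\big).
\end{align*}
If $\dv h=0$, these expand as
\begin{align}
\mathcal X_k&=-\nabla_ku+h_{kl}\nabla_lu-h_{ij}\nabla_ih_{jk}+\tfrac12\nabla_k|h|^2+O(|h|^2|\nabla h|),\label{Xexp}\\
\mathcal P&=\tfrac12\nabla_kh_{ij}\nabla_ih_{jk}-\tfrac14|\nabla h|^2-\tfrac14|\nabla u|^2+O(|h||\nabla h|^2).\label{Pexp}
\end{align}
The next lemma is a variant of the main computation in \cite{BM}, in which the boundary metric is allowed to vary.

\begin{lemma}\label{expansion}
If $h$ is admissible and $|h|\le\frac12$, then
\[
\Big|\int_MfS+2\big(|\Sigma|_g-|\Sigma|\big)+\tfrac14Q(h)\Big|
\le C\int_M\big(f|h||\nabla h|^2+|h|^2|\nabla h|+|h|^3\big),
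\]
where
\[
Q(h)=\int_Mf\big(|\nabla h|^2+2|h|^2+|\nabla u|^2+2u^2\big)-\int_\Sigma\big(u+h(\nu,\nu)\big)^2.
\]
\end{lemma}

\begin{proof}
Write $a=h(\nu,\nu)$ and let $h_\Sigma$ be the restriction of $h$ to $T\Sigma$. Then $|h|^2=a^2+|h_\Sigma|^2$ and $\tr h_\Sigma=u-a$ on $\Sigma$. By \eqref{divform},
\[
\int_MfS=-\int_M\langle\nabla f,\mathcal X\rangle+\int_Mf\Big(\mathcal P+(n-1)\big(|h|^2-u+O(|h|^3)\big)\Big).
\]
For any function $w$,
\begin{equation}\label{green}
\int_M\langle\nabla f,\nabla w\rangle=n\int_Mfw-\int_\Sigma w.
\end{equation}
Also $\dv(h\nabla f)=-fu$, so that $\int_Mfu=\int_\Sigma a$. The terms linear in $h$ therefore add up to $-\int_\Sigma(u-a)$.

For the quadratic terms, we integrate $\dv(u\,h\nabla f)$ and $\dv(h^2\nabla f)$ to obtain
\begin{align*}
-\int_Mh(\nabla f,\nabla u)&=\int_\Sigma ua-\int_Mfu^2,\\
I:=\int_M\nabla_kf\,h_{ij}\nabla_ih_{jk}&=\int_Mf|h|^2-\int_\Sigma a^2.
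\end{align*}
On the sphere $\nabla_k\nabla_ih_{jk}=nh_{ij}-u\bg_{ij}$, since $\dv h=0$. Hence
\[
\int_Mf\,\nabla_kh_{ij}\nabla_ih_{jk}=-I-\int_Mf\big(n|h|^2-u^2\big).
\]
Inserting these identities and \eqref{green}, with $w=|h|^2$, into \eqref{Xexp} and \eqref{Pexp}, we find that the quadratic terms add up to
\[
-\frac14\int_Mf\big(|\nabla h|^2+2|h|^2+|\nabla u|^2+2u^2\big)+\int_\Sigma\big(ua+\tfrac12|h_\Sigma|^2\big).
\]
On the other hand,
\[
2\big(|\Sigma|_g-|\Sigma|\big)=\int_\Sigma\Big((u-a)+\tfrac14(u-a)^2-\tfrac12|h_\Sigma|^2+O(|h|^3)\Big).
\]
The lemma follows, since $ua+\frac14(u-a)^2=\frac14(u+a)^2$ and $\int_\Sigma|h|^3\le C\int_M(|h|^3+|h|^2|\nabla h|)$.
\end{proof}

\subsection{Choice of gauge}

From now on $p=2n$, so that $W^{1,p}\subset C^{1/2}$, and $\tau\in(0,\frac14)$ is fixed. Constants may depend on $n$ and $\tau$. We say that a smooth metric $g$ on $M$ is \emph{$\ep$-small} if
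\[
\|g-\bg\|_{W^{1,p}(M)}+\|g-\bg\|_{C^{1,1/2}(\{f\le3\tau\})}\le\ep .
\]
We need a version of Ebin's slice theorem \cite{Ebin} (cf.\ \cite{FM,BM}) in which the diffeomorphisms slide along the boundary.

\begin{lemma}\label{gauge}
There is a continuous map $g\mapsto\psi$, from a $W^{1,p}$-neighborhood of $\bg$ to the $W^{2,p}$-diffeomorphisms of $M$, with the following property. If $\ep$ is small and $g$ is $\ep$-small, then $\psi$ is smooth, $h=\psi_*g-\bg$ is admissible, and
\begin{equation}\label{small}
\|\psi-\mathrm{id}\|_{W^{2,p}}+\|h\|_{W^{1,p}}+\sup_M|h|+\sup_{\{f\le\tau\}}|\nabla h|\le C\ep.
\end{equation}
\end{lemma}

\begin{proof}
For a small vector field $X\in W^{2,p}$ tangent to $\Sigma$ along $\Sigma$, the map $\psi(x)=(x+X)/|x+X|$ is a diffeomorphism of $M$. Let $\hat g=\psi^*\bg$, with outward unit normal $\hat\nu$, and define
\[
\mathcal G(X,g)=\big(\dv_{\hat g}g,\ g(\hat\nu,\cdot)|_{T\Sigma}\big)\in L^p(M)\times W^{1-1/p,p}(\Sigma).
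\]
The tensor $\psi_*g-\bg$ satisfies the conditions of admissibility exactly when $\mathcal G(X,g)=0$. The map $\mathcal G$ is smooth in $(X,g)\in W^{2,p}\times W^{1,p}$. Its derivative in $X$ at $(0,\bg)$ is $-\mathcal L$, where
\[
\mathcal LX=\big(\dv L_X\bg,\ (L_X\bg)(\nu,\cdot)|_{T\Sigma}\big).
\]
Together with the condition $\langle X,\nu\rangle=0$, this is the boundary value problem associated with the form $\int_M|L_X\bg|^2$. By Korn's inequality it is a self-adjoint elliptic problem, so the $L^p$ and Schauder theories of \cite{ADN} apply. Its kernel and cokernel are the space $\mathfrak k$ of Killing fields tangent to $\Sigma$.

By the implicit function theorem, the equation $\mathcal G(X,g)=(\xi,0)$ has a small solution $X\perp\mathfrak k$, $\xi\in\mathfrak k$. It depends continuously on $g$, and $\|X\|_{W^{2,p}}\le C\|g-\bg\|_{W^{1,p}}$. The field $\psi^*\xi$ is Killing for $\hat g$ and tangent to $\Sigma$, so integration by parts gives
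\[
0=\int_M(\dv_{\hat g}g)(\psi^*\xi)\,dV_{\hat g}=\int_M\langle\xi,\psi^*\xi\rangle\,dV_{\hat g}.
\]
As $\psi$ is $C^1$-close to the identity and $\mathfrak k$ is finite-dimensional, $\xi=0$. If $g$ is smooth, then so is $X$, by elliptic regularity. The first three terms in \eqref{small} are now bounded.

To bound the last one, write $\mathcal G(X,g)=0$ as $\mathcal LX=(E*\nabla^2X+F,\,G)$. On $\{f\le3\tau\}$, both $E$ and $F$ are $O(\ep)$ in $C^{1/2}$. The term $G$ is a smooth function of $(x,X,\nabla X,g)$ that vanishes at $(x,0,0,\bg)$ together with its derivative in $\nabla X$. Let $\chi$ be a cutoff function of $f$, equal to $1$ on $\{f\le2\tau\}$ and supported in $\{f<3\tau\}$. Since $\|X\|_{C^{1,1/2}}\le C\ep$, Schauder's estimate gives
\[
\|\chi X\|_{C^{2,1/2}}\le C\ep\|\chi X\|_{C^{2,1/2}}+C\ep .
\]
Absorbing the first term, we obtain $|\nabla h|\le C\ep$ on $\{f\le\tau\}$.
\end{proof}

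\subsection{The basic estimate}

The following estimate combines the preceding results. It assumes no sign on the scalar curvature.

\begin{proposition}\label{basic}
There are $\ep_0,c,C>0$ with the following property. Let $g$ be $\ep_0$-small, and let $\Sigma$ be minimal for $g$. Let $\psi$ and $h$ be as in Lemma~\ref{gauge}, let $J$ be the Jacobian of $\psi$, and let $S=R_g-n(n-1)$. Then
\begin{equation}\label{basiceq}
2\big(|\Sigma|_g-|\Sigma|\big)+\int_M(f\circ\psi)\,J\,S+c\|h\|_f^2\le C\|S\|_*^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $J$ is bounded in $W^{1,p}$ and $p>n$, the map $\phi\mapsto(\phi\circ\psi)J$ is bounded on $H^1(M)$. Hence $\|S\circ\psi^{-1}\|_*\le C\|S\|_*$. We may therefore replace $g$ by $\psi_*g=\bg+h$ and prove \eqref{basiceq} with $\int_MfS$ as its second term. We write $\ep=\ep_0$ and $u=\tr h$.

\emph{Step 1: the remainder.} By \eqref{small}, $|h||\nabla h|\le C\ep(|h|+\sqrt f\,|\nabla h|)$ on $M$. Lemma~\ref{hardy}(i) then gives
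\begin{equation}\label{hDh}
\big\||h||\nabla h|\big\|_{L^2}+\big\||h|^2\big\|_{L^2}\le C\ep\|h\|_f .
\end{equation}
Consequently, Lemma~\ref{expansion} yields
\begin{equation}\label{step1}
2\big(|\Sigma|_g-|\Sigma|\big)+\int_MfS+\tfrac14Q(h)\le C\ep\|h\|_f^2 .
\end{equation}

\emph{Step 2: the trace.} Let $A,B$ denote indices tangent to $\Sigma$. Since $\Sigma$ is totally geodesic for $\bg$ and $h_{A\nu}=0$ along it, we have $\nabla_Ah_{B\nu}=0$ there. Thus
\[
H_g=\tfrac12(g^{\nu\nu})^{1/2}g^{AB}\nabla_\nu h_{AB},\qquad
\langle\mathcal X,\nu\rangle=-g^{\nu\nu}g^{AB}\nabla_\nu h_{AB}.
\]
Minimality therefore means that $\langle\mathcal X,\nu\rangle=0$. Testing \eqref{divform} with $\phi\in H^1(M)$ and using \eqref{Xexp}, we get
\begin{multline}\label{weak}
\Big|\int_M\big(\langle\nabla u,\nabla\phi\rangle-(n-1)u\phi-S\phi\big)\Big|\\
\le C\int_M\Big(|h||\nabla h||\nabla\phi|+\big(|h|^2+|\nabla h|^2\big)|\phi|\Big).
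\end{multline}
On $\{f\le\tau\}$ we have $|\nabla h|^2\le C\ep^2$, so Lemma~\ref{hardy}(ii) shows that
\[
\int_{\{f\le\tau\}}|\nabla h|^2|\phi|\le C\ep\|h\|_f\|\phi\|_{H^1}.
\]
On the complement, the H\"older and Sobolev inequalities give
\[
\int_{\{f>\tau\}}|\nabla h|^2|\phi|
\le\|\nabla h\|_{L^2(\{f>\tau\})}\|\nabla h\|_{L^{2n}}\|\phi\|_{L^{2n/(n-1)}}
\le C\ep\|h\|_f\|\phi\|_{H^1}.
\]
Together with \eqref{hDh}, this bounds the right side of \eqref{weak} by $C\ep\|h\|_f\|\phi\|_{H^1}$. The Neumann eigenvalues of $M$ are $0,n,2(n+1),\dots$, and $n-1$ is not among them. Hence
\begin{equation}\label{step2}
\|u\|_{H^1}\le C\|S\|_*+C\ep\|h\|_f .
\end{equation}

\emph{Step 3: the quadratic form.} For $\alpha\le n$, the field $h\nabla x_\alpha$ is tangent to $\Sigma$ and has divergence $-x_\alpha u$. So $u$ is orthogonal to $x_1,\dots,x_n$, which span the Neumann kernel of $\Delta+n$. We can thus solve
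\[
-(n-1)(\Delta w+nw)=u,\qquad \partial_\nu w=0,\qquad\|w\|_{H^3}\le C\|u\|_{H^1}.
\]
The tensor $h'=\nabla^2w-(\Delta w+(n-1)w)\bg$ is admissible, has trace $u$, and satisfies $\|h'\|_{H^1}\le C\|u\|_{H^1}$. Therefore $k=h-h'$ is admissible and traceless. Put $N(h)^2=\int_Mf(|\nabla h|^2+2|h|^2)$. By \eqref{trace2} and the trace theorem,
\[
\|u+h(\nu,\nu)\|_{L^2(\Sigma)}\le\sqrt\theta\,N(k)+C\|u\|_{H^1}\le\sqrt\theta\,N(h)+C\|u\|_{H^1}.
\]
It follows that
\[
Q(h)\ge\frac{1-\theta}2\|h\|_f^2-C\|u\|_{H^1}^2 .
\]
We insert this and \eqref{step2} into \eqref{step1}. For small $\ep$ we obtain \eqref{basiceq}.
\end{proof}

\begin{remark}\label{weight}
Since $\psi$ preserves $\Sigma$ and is $C^1$-close to the identity, we may assume that $(f\circ\psi)J\ge f/4$.
\end{remark}

\section{Proof of the Main Results}\label{proofs}

\subsection{Proof of Theorem \ref{thmA}}

\begin{proof}
Take $\tau=\frac18$. If $\|g-\bg\|_{C^2}\le\ep$, then $g$ is $C\ep$-small and $0\le S\le C\ep$. By Lemma~\ref{hardy}(ii),
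\[
\|S\|_*^2\le C\ep\int_MfS.
\]
For small $\ep$, Proposition~\ref{basic} and Remark~\ref{weight} give
\[
2\big(|\Sigma|_g-|\mathbb S^{n-1}|\big)+\frac18\int_MfS+c\|h\|_f^2\le0.
\]
This proves \eqref{area}. If equality holds, then $h=0$, that is, $g=\psi^*\bg$. The converse is clear.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}
Let $m=n-1$. As in \cite{BMN}, we need a smooth function $\eta$ on $\Sigma$ such that
\begin{equation}\label{eta}
F:=-\Delta_\Sigma\eta-m\eta>0,\qquad \int_\Sigma\big(|\nabla\eta|^2-m\eta^2\big)=\int_\Sigma\eta F>0 .
\end{equation}
To find one, let $F$ be the sum of the heat kernels of $\Sigma$ at time $\sigma$ centered at two antipodal points. Then $F$ is positive and even, so we can solve for $\eta$. If $\lambda_\ell$ are the eigenvalues of $\Sigma$ and $d_\ell$ their multiplicities, then
\[
\int_\Sigma\eta F=\frac4{|\Sigma|}\sum_{\ell\ \mathrm{even}}\frac{d_\ell\,e^{-2\lambda_\ell\sigma}}{\lambda_\ell-m}.
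\]
This tends to $+\infty$ as $\sigma\to0$, because $m\ge2$. So \eqref{eta} holds for small $\sigma$.

Let $M_t\subset\mathbb S^n$ be the perturbation of $M$ bounded by $\Sigma_t=\{\exp_x(t\eta(x)\nu):x\in\Sigma\}$. By \eqref{eta}, for small $t>0$ its mean curvature and area satisfy
\[
H_t=tF+O(t^2)\ \text{ in }C^2,\qquad |\Sigma_t|\ge|\Sigma|+c_0t^2,\quad c_0>0 .
\]
Fix a smooth function $\zeta$ on $[0,\infty)$ that vanishes on $[1,\infty)$, has $\zeta'(0)=-1$, and has $\zeta''$ nonnegative and nonincreasing. Then $0\le\zeta\le|\zeta'|\le\zeta''$. Let $\rho$ be the distance to $\Sigma_t$, and extend $H_t$ to be constant along normal geodesics. For $\delta\in(0,1)$ define
\[
\phi=-\frac{\delta t\,H_t}{m}\,\zeta\Big(\frac{\rho}{\delta t}\Big)\le0,\qquad g_t=e^{2\phi}\bg\ \text{ on }M_t .
\]
On $\Sigma_t$ we have $m\,\partial_\nu\phi=-H_t$, so $\Sigma_t$ is minimal for $g_t$. Moreover
\[
-\Delta\phi=\Big(\frac{H_t}{m\delta t}+O(t)\Big)\zeta'',\qquad |\nabla\phi|^2\le Ct^2\zeta'' .
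\]
For small $t$ it follows that
\[
R_{g_t}=e^{-2\phi}\big(nm-2m\Delta\phi-m(m-1)|\nabla\phi|^2\big)\ge nm.
\]
Also $|\Sigma_t|_{g_t}\ge|\Sigma|+c_0t^2-C\delta t^2$, which exceeds $|\Sigma|$ once $\delta$ is fixed small.

Finally, $\|\phi\|_{C^1}=O(t)$, and $\nabla^2\phi$ is bounded and supported in a set of volume $O(t)$. It remains to pull back $g_t$ by diffeomorphisms $M\to M_t$ that converge smoothly to the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\begin{proof}
We extend $g$ by the round metric and apply Proposition~\ref{basic} to smooth approximations of the extension. Fix $\tau>0$ with $4\tau<\min_\Omega f$. Constants may now depend on $\Omega$.

Let $\nu$ and $\nu_g$ be the outward unit normals of $\partial\Omega$ for $\bg$ and $g$, and let $\rho$ be the distance to $\partial\Omega$. Extend $\nu-\nu_g$ to a vector field $Z$ supported in a collar, with $\|Z\|_{C^2}\le C\ep$. The map $\Phi(x)=\exp_x(\rho Z)$ is a diffeomorphism of $\Omega$, is $C^2$-close to the identity, fixes $\partial\Omega$, and sends $\nu$ to $\nu_g$. Replacing $g$ by $\Phi^*g$, we may assume that $g=\bg$ at every point of $\partial\Omega$ and
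\begin{equation}\label{bounds}
\|g-\bg\|_{C^1(\Omega)}\le C\ep,\qquad 0\le R_g-n(n-1)\le C\ep,\qquad 0\le H_g-H_{\bg}\le C\ep .
\end{equation}

Extend $g$ by $\bg$ to a Lipschitz metric on $M$. Choose smooth metrics $g_j\to g$ in $W^{1,p}$ that agree with $\bg$ on $\{f\le3\tau\}$. For large $j$ they are $C\ep$-small, $\Sigma$ is minimal for $g_j$, and $|\Sigma|_{g_j}=|\Sigma|$.

Let $S_j=R_{g_j}-n(n-1)$. In \eqref{divform}, the terms $\mathcal X$ and $\mathcal P$ converge in $L^2$, since $p\ge4$. Hence $S_j$ converges in the norm $\|\cdot\|_*$. Because $g-\bg$ vanishes along $\partial\Omega$, the inner boundary value of $\langle\mathcal X,\nu\rangle$ is $-2(H_g-H_{\bg})$, while $\mathcal X=0$ outside $\Omega$. So the limit is the nonnegative measure $\mu$ given by
\[
\int\phi\,d\mu=\int_\Omega\big(R_g-n(n-1)\big)\phi+2\int_{\partial\Omega}(H_g-H_{\bg})\phi .
\]
By \eqref{bounds} and the trace theorem,
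\[
\|\mu\|_*^2\le C\int_\Omega\big(R_g-n(n-1)\big)^2+C\int_{\partial\Omega}(H_g-H_{\bg})^2\le C\ep\,\mu(\Omega).
\]

Let $\psi_j$, $J_j$ and $h_j$ be associated with $g_j$ as in Proposition~\ref{basic}. By Lemma~\ref{gauge}, $\psi_j$ converges in $W^{2,p}$ to a diffeomorphism $\psi$. Thus $(f\circ\psi_j)J_j$ converges in $H^1$ and uniformly, and by Remark~\ref{weight} its limit is at least $\tau$ on $\Omega$. Passing to the limit in \eqref{basiceq}, we obtain
\[
\tau\,\mu(\Omega)+c\limsup_{j\to\infty}\|h_j\|_f^2\le C\ep\,\mu(\Omega).
\]
For small $\ep$ this forces $\|h_j\|_f\to0$. By Lemma~\ref{hardy}(i), $g_j-\psi_j^*\bg\to0$ in $L^2$, and hence $g=\psi^*\bg$ on $M$.

On the connected set $M\setminus\Omega$, the map $\psi$ is a local isometry of $\bg$. It therefore agrees there with an isometry $\Theta$ of $\mathbb S^n$, which preserves $M$ because $\psi$ does. The diffeomorphism $\Theta^{-1}\circ\psi$ is the identity outside $\Omega$, so it preserves $\Omega$ and fixes $\partial\Omega$. It pulls $\bg$ back to $g$, and it is smooth on $\Omega$ because it is an isometry between smooth metrics. Composing with $\Phi^{-1}$ completes the proof.
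\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. \textbf{17} (1964), 35--92.

\bibitem{BGH} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D \textbf{30} (1984), 2447--2451.

\bibitem{BM} S. Brendle and F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. \textbf{88} (2011), 379--394.

\bibitem{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. \textbf{185} (2011), 175--197.

\bibitem{CMT} G. Cox, P. Miao and L.-F. Tam, \emph{Remarks on a scalar curvature rigidity theorem of Brendle and Marques}, Asian J. Math. \textbf{17} (2013), 457--470.

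\bibitem{DGR} R. Di\'ogenes, J. Gon\c calves and E. Ribeiro Jr, \emph{Spectral properties for critical metrics of the volume functional}, arXiv:2609.18717 (2026).

\bibitem{Ebin} D. G. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970, 11--40.

\bibitem{E} M. Eichmair, \emph{The size of isoperimetric surfaces in $3$-manifolds and a rigidity result for the upper hemisphere}, Proc. Amer. Math. Soc. \textbf{137} (2009), 2733--2740.

\bibitem{FM} A. E. Fischer and J. E. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. \textbf{42} (1975), 519--547.

\bibitem{HW1} F. Hang and X. Wang, \emph{Rigidity and non-rigidity results on the sphere}, Comm. Anal. Geom. \textbf{14} (2006), 91--106.

\bibitem{HW2} F. Hang and X. Wang, \emph{Rigidity theorems for compact manifolds with boundary and positive Ricci curvature}, J. Geom. Anal. \textbf{19} (2009), 628--642.

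\bibitem{KI} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Progr. Theoret. Phys. \textbf{110} (2003), 701--722.

\bibitem{LL} D. A. Lee and P. G. LeFloch, \emph{The positive mass theorem for manifolds with distributional curvature}, Comm. Math. Phys. \textbf{339} (2015), 99--120.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. \textbf{161} (2012), 2725--2752.

\bibitem{MT} P. Miao and L.-F. Tam, \emph{Scalar curvature rigidity with a volume constraint}, Comm. Anal. Geom. \textbf{20} (2012), 1--30.

\bibitem{MO} M. Min-Oo, \emph{Scalar curvature rigidity of certain symmetric spaces}, CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998, 127--136.

\bibitem{QY} J. Qing and W. Yuan, \emph{On scalar curvature rigidity of vacuum static spaces}, Math. Ann. \textbf{365} (2016), 1257--1277.

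\bibitem{QX} G. Qiu and C. Xia, \emph{A generalization of Reilly's formula and its applications to a new Heintze--Karcher type inequality}, Int. Math. Res. Not. IMRN (2015), 7608--7619.

\bibitem{XX} C. Xia and C. Xiong, \emph{Escobar's conjecture on a sharp lower bound for the first nonzero Steklov eigenvalue}, Peking Math. J. \textbf{7} (2024), 759--778.

\end{thebibliography}

\end{document}
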